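\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}

\title{Convexity and uniqueness of planar spectral minimizers with volume and inclusion constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the first Dirichlet eigenvalue among the subsets of prescribed area of a bounded convex planar set. We prove that the optimal set is convex and unique up to translations, with no smoothness or symmetry assumption on the box. This answers, in the plane, a question of Henrot. We also obtain a Brunn--Minkowski type inequality with respect to the box, the equivalence of the constrained and the linearly penalized problems, and a sharp lower bound for partitions. The proof replaces the inclusion constraint by a translation invariant cost, and combines blowup analysis, a nodal domain argument, the Legendre transform and convex duality.
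\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be a bounded connected open set, called the box, and let $0<a<|\Omega|$. Andrade, Moreira dos Santos, Santos and Tavares \cite{ASST} studied the partition problem
\begin{equation}\label{partition}
\inf\Big\{\sum_{i=1}^k\lambda_1(\omega_i)\ \Big|\ \omega_i\subset\Omega\text{ nonempty, open, pairwise disjoint},\ \sum_{i=1}^k|\omega_i|=a\Big\},
\end{equation}
where $\lambda_1$ is the first Dirichlet eigenvalue of the Laplacian. Each cell of an optimal partition solves, in the room left by the others, the one-phase problem
\begin{equation}\label{onephase}
c_a(\Omega):=\inf\{\lambda_1(\omega)\mid\omega\subset\Omega\text{ open},\ |\omega|=a\}.
\end{equation}
This paper is about the global shape of the solutions of \eqref{onephase}.

\smallbreak

Existence and local regularity are well understood. Buttazzo and Dal Maso \cite{BD} obtained a quasi-open solution of \eqref{onephase}, and Brian\c con, Hayouni and Pierre \cite{BHP} an open one. Brian\c con and Lamboley \cite{BL} proved that the free boundary $\partial\omega\cap\Omega$ is analytic outside a negligible set, which is empty for $N=2$. Regularity up to a smooth box is due to Russ, Trey and Velichkov \cite{RTV}; see also \cite{CS}. For $k\geq2$, open optimal partitions were constructed in \cite{ASST}, and their free boundaries were described by Mazzoleni, Santos and Tavares \cite{MST}. For recent progress on planar branching points, and on the limit of many cells without volume constraint, see \cite{FSV} and \cite{Zh} respectively.

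Much less is known about what the solutions look like, even for $k=1$. If $\Omega$ contains a ball of measure $a$, that ball is optimal by the Faber--Krahn inequality. Otherwise the solution presses against the box and is not explicit. Henrot \cite[Section 3.4]{He} posed the following open problem:
\begin{center}
\emph{if $\Omega$ is convex, must the solutions of \eqref{onephase} be convex?}
\end{center}
To our knowledge, neither this question nor that of uniqueness has been settled in any dimension $N\geq 2$.

For the perimeter in place of $\lambda_1$, the planar answer is positive and the solutions are explicit \cite{SZ}. For Bernoulli problems with prescribed boundary data, convex solutions can be studied by comparison arguments and Minkowski combinations, see for instance \cite{CT}. These methods do not apply directly to \eqref{onephase}. Taking convex hulls increases the area, Minkowski combinations may increase it too, and symmetrizations leave the box. Moreover, the eigenvalue and the Bernoulli constant are both unknown Lagrange multipliers.

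\subsection{Statement of the main results and structure of the paper}

From now on $N=2$, and we identify sets that differ by a set of zero capacity. Our main result answers both questions in the plane.

\begin{Theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded convex open set and let $0<a<|\Omega|$. Then:
\begin{enumerate}[i)]
\item every solution of \eqref{onephase} is a convex set of class $C^1$;
\item any two solutions of \eqref{onephase} are translates of each other.
\end{enumerate}
\end{Theorem}

Translations cannot be excluded, as small discs show. The proof also reveals a hidden convexity of the problem with respect to its data. For $\lambda>\lambda_1(\Omega)$, set
\[
A_\lambda(\Omega):=\inf\{|\omega|\mid\omega\subset\Omega\text{ open},\ \lambda_1(\omega)\leq\lambda\}.
\]

\begin{Theorem}\label{thm:BM}
Let $\Omega,\Omega_0,\Omega_1\subset\R^2$ be bounded convex open sets.
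\begin{enumerate}[i)]
\item If $\lambda>\max\{\lambda_1(\Omega_0),\lambda_1(\Omega_1)\}$ and $0<t<1$, then
\[
A_\lambda\big((1-t)\Omega_0+t\Omega_1\big)\leq(1-t)A_\lambda(\Omega_0)+tA_\lambda(\Omega_1).
\]
\item The function $a\mapsto c_a(\Omega)$ is strictly convex on $(0,|\Omega|)$. For each $a$ there is $m>0$ such that the solutions of \eqref{onephase} are exactly the minimizers of $\lambda_1(\omega)+m|\omega|$ among the open subsets of $\Omega$.
\end{enumerate}
\end{Theorem}

In a bounded box there is no scaling argument to pass from the measure constraint to a linear penalization, a difficulty stressed in \cite{ASST,MST}. Part ii) removes it for one phase in a convex planar box. For partitions, we deduce the following.

\begin{Theorem}\label{thm:partitions}
Let $\Omega$ and $a$ be as in Theorem \ref{thm:main}, and let $(\omega_1,\ldots,\omega_k)$ solve \eqref{partition}.
\begin{enumerate}[i)]
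\item If the convex hull of $\omega_i$ meets no other cell, then $\omega_i$ is convex.
\item We have $\sum_i\lambda_1(\omega_i)\geq k\,c_{a/k}(\Omega)$. Equality holds if and only if $\Omega$ contains $k$ disjoint translates of the convex set that achieves $c_{a/k}(\Omega)$, and then every $\omega_i$ is such a translate.
\end{enumerate}
\end{Theorem}

In the plane, part ii) extends the result of \cite{ASST} that optimal partitions consist of equal balls when $a$ is small.

\smallbreak

The main idea is to remove the box and keep only the force that it exerts. This force is a measure $\mu$ on the circle of directions. We minimize
\[
|\omega|+\int_{\Sp}h_\omega\,d\mu\qquad\text{subject to}\qquad\lambda_1(\omega)\leq1,
\]
where $h_\omega$ is the support function of the convex hull of $\omega$, and $\omega$ is an arbitrary set. This functional is translation invariant and submodular, so a minimizer $u$ can be compared with the maximum and the minimum of $u$ and its translates. It follows that every nodal domain of every directional derivative of $u$ reaches the boundary of the convex hull (Proposition \ref{prop:nodal}). In the plane, this forces convexity.

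Uniqueness comes from an exact identity along Minkowski combinations, in which the gain in the eigenvalue outweighs the loss in area (Proposition \ref{prop:unique}). Finally, uniqueness for the auxiliary problem shows that there is no duality gap. Hence every solution of \eqref{onephase} is a minimizer for some $\mu$.

Several ingredients have a history. The term $\int h\,d\mu$ appears in the variational approach to Minkowski problems, used for $\lambda_1$ among convex bodies by Jerison \cite{Je}. Planar nodal arguments for linearized equations were used by Lin \cite{Lin} and by Cabr\'e and Chanillo \cite{CC}. The interpolation in Section \ref{sec:unique} is the one behind the Brunn--Minkowski inequality for $\lambda_1$ \cite{BrLi,Co}, and $|\nabla u|^2+u^2$ is Payne's $P$-function \cite{Sperb}. The dimension enters in an essential way in Propositions \ref{prop:convex} and \ref{prop:unique}, and we do not settle Henrot's question for $N\geq3$.

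\smallbreak

Section \ref{sec:prelim} introduces the auxiliary problem. Sections \ref{sec:reg}, \ref{sec:convex} and \ref{sec:unique} prove the regularity, convexity and uniqueness of its minimizers. Section \ref{sec:end} contains the duality argument and the proofs of the theorems. Appendix \ref{app} contains a second variation formula and the results that we quote.

\section{Preliminaries and existence of minimizers for the problem without a box}\label{sec:prelim}

Let $\mathcal H$ be the set of nonnegative, nonzero functions of $H^1(\R^2)$ with compact support. Let $\mathcal M$ be the set of finite nonnegative Borel measures $\mu$ on $\Sp$ such that $\int\theta\,d\mu(\theta)=0$. For a bounded set $E$, let $h_E(\theta)=\sup_{x\in E}x\cdot\theta$. Given $v\in\mathcal H$ and $\mu\in\mathcal M$, define
\[
R(v)=\frac{\|\nabla v\|_2^2}{\|v\|_2^2},\qquad q(v)=\|\nabla v\|_2^2-\|v\|_2^2,\qquad V(v)=|\{v>0\}|,\qquad L_\mu(v)=\int_{\Sp}h_{\supp v}\,d\mu .
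\]
The quantity $L_\mu(v)$ is translation invariant, and therefore nonnegative. The auxiliary problem is
\begin{equation}\label{aux}
g(\mu):=\inf\{V(v)+L_\mu(v)\mid v\in\mathcal H,\ R(v)\leq1\}.
\end{equation}

\begin{Lemma}\label{lem:exist}
If $\mu\geq\eps\,d\theta$ for some $\eps>0$, then $g(\mu)$ is achieved.
\end{Lemma}

\begin{proof}
Take a minimizing sequence $v_n$ with $\|v_n\|_2=1$. By Cauchy's formula, the convex hulls of the supports have bounded perimeter. After translating and passing to a subsequence, they converge in the Hausdorff sense to a compact convex set, and $v_n\to v$ weakly in $H^1$, strongly in $L^2$ and almost everywhere. The limit set contains $\supp v$, so $L_\mu(v)\leq\lim L_\mu(v_n)$. Also $R(v)\leq1$ and, by Fatou's lemma, $V(v)\leq\liminf V(v_n)$.
\end{proof}

Until the end of Section \ref{sec:unique}, $\mu\in\mathcal M$ is arbitrary and $u$ is a minimizer of \eqref{aux}. We normalize $u$ by
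\begin{equation}\label{norm}
\|u\|_2^2=V(u)+\tfrac12L_\mu(u),
\end{equation}
and we denote by $K$ the interior of the convex hull of $\supp u$.

\begin{Lemma}\label{lem:basic}
We have $R(u)=1$. For every $v\in\mathcal H$ and every $\beta\geq L_\mu(v)$,
\begin{align}
R(v)V(v)+\sqrt{R(v)}\,\beta&\geq g(\mu),\label{scale}\\
q(v)+V(v)+\beta&\geq g(\mu)+\big(R(v)-1\big)\big(\|v\|_2^2-V(v)-\tfrac12\beta\big).\label{key}
\end{align}
\end{Lemma}

\begin{proof}
The function $v(\cdot/\sqrt{R(v)})$ is admissible in \eqref{aux}. This gives \eqref{scale} and, for $v=u$, the equality $R(u)=1$. Since $\sqrt R\leq1+\frac12(R-1)$, we get $g(\mu)\leq V(v)+\beta+(R(v)-1)(V(v)+\frac12\beta)$. As $q(v)=(R(v)-1)\|v\|_2^2$, this is \eqref{key}.
\end{proof}

By \eqref{norm}, both factors in the last term of \eqref{key} vanish at $v=u$, $\beta=L_\mu(u)$. This term will act as a second order error.

\begin{Lemma}\label{lem:interior}
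The function $u$ is continuous in $\R^2$, and $u\leq C\dist(\cdot,\partial K)$. The set $\omega:=\{u>0\}$ is connected, $\lambda_1(\omega)=1$, and $-\Delta u=u$ in $\omega$. The free boundary $\partial\omega\cap K$ is analytic, with $\omega$ on one side of it, and $|\nabla u|=1$ there.
\end{Lemma}

\begin{proof}
By \eqref{scale}, $u$ minimizes $R$ among the nonzero $v\in H^1_0(K)$ with $|\{v\neq0\}|\leq V(u)$. If $V(u)=|K|$, then $u$ is a first eigenfunction of $K$. Otherwise Proposition \ref{prop:known} applies in the box $K$. In both cases $u$ is bounded, it is continuous in $K$, and $-\Delta u\leq\|u\|_\infty$ in $K$. Comparison with $\frac12\|u\|_\infty\, s\,(\operatorname{diam}K-s)$, where $s$ is the distance to a supporting line of $K$, gives $u\leq C\dist(\cdot,\partial K)$.

The restriction of $u$ to any component of $\omega$ has Rayleigh quotient $1$. By minimality $\omega$ is connected, and $u$, being positive, is its first eigenfunction. Finally, apply \eqref{key} with $v=u\circ(\mathrm{id}+t\xi)$, $\xi\in C_c^\infty(K;\R^2)$, and $\beta=L_\mu(u)$. The last term is $O(t^2)$, so the first variation of $q+V$ vanishes. This means that $|\nabla u|=1$ on $\partial\omega\cap K$.
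\end{proof}

\section{Regularity of minimizers up to the convex hull}\label{sec:reg}

We call $\Sigma:=\partial\omega\cap\partial K$ the \emph{contact set}. Since $K$ is only known to be convex, we cannot quote the boundary regularity results of \cite{CS,RTV}. We prove what we need by the methods of Alt and Caffarelli \cite{AC} and Weiss \cite{We}.

\begin{Lemma}\label{lem:lip}
The function $u$ is Lipschitz in $\R^2$. There is $\delta>0$ such that $\sup_{B_{2r}(z)}u\geq\delta r$ for all $z\in\partial\omega$ and all sufficiently small $r$, uniformly in $z$.
\end{Lemma}

\begin{proof}
Let $x\in\omega$, let $y$ be a nearest point of $\partial\omega$, and set $r=|x-y|$. If $y\in\partial K$, then $u(x)\leq Cr$ by Lemma \ref{lem:interior}. If $y\in K$, Harnack's inequality and Hopf's barrier give $u(x)\leq Cr|\nabla u(y)|=Cr$. In both cases $|\nabla u(x)|\leq Cu(x)/r\leq C$.

Suppose now that $u\leq\delta r$ in $B_{2r}=B_{2r}(z)$, with $\delta\leq1$. Let $\varphi=2\delta r(1-r/|x-z|)^+$, and set $v=\min\{u,\varphi\}$ in $B_{2r}$ and $v=u$ elsewhere. Then $R(v)-1=O(r^2)$ and $V(u)-V(v)=|\omega\cap B_r|$. For small $r$, inequality \eqref{key} with $\beta=L_\mu(u)$ gives
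\[
\int\big(|\nabla u|^2-|\nabla v|^2\big)+\tfrac12|\omega\cap B_r|\leq2\int(u^2-v^2)\leq4\delta r\int(u-v).
\]
In $B_{2r}\setminus B_r$ we have $|\nabla u|^2-|\nabla v|^2\geq2\nabla\varphi\cdot\nabla(u-v)$ and $-\Delta\varphi\geq\delta/(4r)\geq2\delta r$. Integrating by parts, and using $\int_{\partial B_r}u\leq\int_{B_r}(|\nabla u|+2u/r)$, we obtain
\[
\int_{B_r}|\nabla u|^2+\tfrac12|\omega\cap B_r|\leq4\delta\int_{\partial B_r}u+4\delta r\int_{B_r}u\leq C\delta\Big(\int_{B_r}|\nabla u|^2+|\omega\cap B_r|\Big).
\]
For small $\delta$ this forces $|\omega\cap B_r|=0$, which contradicts $z\in\partial\omega$.
\end{proof}

\begin{Lemma}\label{lem:blowup}
The set $K$ has a unique outer unit normal $\nu(z)$ at every $z\in\Sigma$. If $z_n\in\Sigma$, $z_n\to z$ and $r_n\to0^+$, then, along a subsequence,
\[
u_n(y):=\frac{u(z_n+r_ny)}{r_n}\longrightarrow u_\infty(y)=\alpha\,(-y\cdot\nu(z))^+\qquad\text{for some }\alpha\geq1.
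\]
The convergence is locally uniform and in $H^1_{loc}$, and $\chi_{\{u_n>0\}}\to\chi_{\{u_\infty>0\}}$ almost everywhere.
\end{Lemma}

\begin{proof}
\emph{Step 1 (Monotonicity).} Write $E(v,B)=\int_B|\nabla v|^2+|\{v>0\}\cap B|$. Let $z\in\Sigma$, and let $v\geq0$ be an $M$-Lipschitz function that vanishes outside $K$ and equals $u$ outside $B_r(z)$. With $\beta=L_\mu(u)$, both factors in the last term of \eqref{key} are $O(r^2)$, and $\int|u^2-v^2|=O(r^4)$. Hence
\begin{equation}\label{almost}
E(u,B_r(z))\leq E(v,B_r(z))+C_Mr^4.
\end{equation}
Since $K$ is convex, we may take for $v$ in $B_r(z)$ the one-homogeneous extension $\tilde u$, centered at $z$, of $u|_{\partial B_r(z)}$. For $W(z,r)=r^{-2}E(u,B_r(z))-r^{-3}\int_{\partial B_r(z)}u^2$, differentiation gives
\[
\partial_rW=\frac2{r^3}\big(E(\tilde u,B_r(z))-E(u,B_r(z))\big)+\frac1{r^2}\int_{\partial B_r(z)}\Big(\partial_\rho u-\frac ur\Big)^2,
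\]
where $\partial_\rho$ is the radial derivative. Thus $W(z,r)+Cr^2$ is bounded and nondecreasing for small $r$. Moreover, for every $S>0$,
\begin{equation}\label{hom}
\int_{B_S}\frac1{|y|^2}\Big(\partial_\rho u_n-\frac{u_n}{|y|}\Big)^2dy\leq W(z_n,Sr_n)-W(z_n,0^+)+CS^2r_n^2.
\end{equation}

\emph{Step 2 (Fixed center).} By Lemma \ref{lem:lip}, a subsequence of $u_n$ converges locally uniformly to some $u_\infty\not\equiv0$, which is harmonic where it is positive. For $\eta\in C_c^\infty(\R^2)$,
\[
\int\eta|\nabla u_n|^2=-\int u_n\nabla u_n\cdot\nabla\eta+r_n^2\int\eta u_n^2\longrightarrow-\int u_\infty\nabla u_\infty\cdot\nabla\eta=\int\eta|\nabla u_\infty|^2,
\]
so the convergence is strong in $H^1_{loc}$.

Assume that $z_n\equiv z$. By \eqref{hom}, $u_\infty$ is one-homogeneous, so each component of $\{u_\infty>0\}$ is a half-plane. Since $u_\infty$ vanishes outside the tangent cone of $K$ at $z$, this cone is a half-plane and $u_\infty=\alpha(-y\cdot\nu(z))^+$ with $\alpha>0$. The sets $\{u_n>0\}$ lie in this half-plane, so their characteristic functions converge. It follows that $W(z,0^+)=\pi/2$ for every $z\in\Sigma$.

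\emph{Step 3 (Moving centers).} By Dini's theorem, $W(\cdot,r)\to\pi/2$ uniformly on the compact set $\Sigma$. So the right-hand side of \eqref{hom} tends to zero for any sequence $z_n\to z$. Since $\nu(z_n)\to\nu(z)$, the conclusions of Step 2 hold for such sequences as well.

It remains to show that $\alpha\geq1$. Let $\nu=\nu(z)$ and $0\leq\eta\in C_c^\infty(B_1)$. Points of $K$ near $z$ stay in $K$ when moved slightly in the direction $-\nu$. Hence, for small $\eps>0$, the function $u_n(y+\eps\eta(y)\nu)$ is the rescaling of a competitor in \eqref{almost}. In the limit,
\[
E(u_\infty,B_1)\leq E\big(u_\infty(\cdot+\eps\eta\nu),B_1\big).
\]
Differentiating at $\eps=0$ gives $(\alpha^2-1)\int_{\{y\cdot\nu=0\}}\eta\geq0$.
\end{proof}

\begin{Proposition}\label{prop:C1}
The set $\omega$ is of class $C^1$. The vector field $X:=-\nabla u/\max\{1,|\nabla u|\}$ extends continuously to $\overline\omega$, and on $\partial\omega$ it equals the outer unit normal $\nu$.
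\end{Proposition}

\begin{proof}
By Lemma \ref{lem:interior}, only contact points need attention. Let $x_n\in\omega$ converge to $z\in\Sigma$. We claim that, along a subsequence, $\nabla u(x_n)\to-\alpha\nu(z)$ with $\alpha\geq1$.

Let $z_n$ be a point of $\Sigma$ nearest to $x_n$, and apply Lemma \ref{lem:blowup} with $r_n=|x_n-z_n|$. We may assume that $y_n:=(x_n-z_n)/r_n\to y$, where $y\cdot\nu(z)\leq0$. If $y\cdot\nu(z)<0$, the claim follows from interior estimates.

Suppose that $y\cdot\nu(z)=0$. The ball $B_1(y_n)$ contains no rescaled contact point. In this ball, $u_n$ is therefore a classical solution of
\[
\Delta u_n=-r_n^2u_n\ \text{ in }\{u_n>0\},\qquad|\nabla u_n|=1\ \text{ on }\partial\{u_n>0\}.
\]
In particular, for $\xi\in C_c^\infty(B_{1/2}(y);\R^2)$,
\[
\int\big(|\nabla u_n|^2-r_n^2u_n^2+\chi_{\{u_n>0\}}\big)\operatorname{div}\xi-2\nabla u_n\cdot D\xi\,\nabla u_n=0.
\]
Passing to the limit gives $\alpha=1$. Since $u_n\to u_\infty$ uniformly and $u_n$ vanishes outside a half-plane that converges to $\{u_\infty>0\}$, Proposition \ref{prop:DS} applies near $y$ for large $n$. So $u_n$ is uniformly $C^{1,\gamma}$ up to its free boundary, and $\nabla u(x_n)=\nabla u_n(y_n)\to-\nu(z)$. The claim is proved, and with it the continuity of $X$.

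For every $\eps>0$, there is now a neighborhood of $z$ in which $u$ is nondecreasing in all unit directions $d$ with $d\cdot\nu(z)<-\eps$. Thus $\omega$ is locally a subgraph, with a Lipschitz constant that tends to zero as the neighborhood shrinks. So $\partial\omega$ has normal $X$ at every point, and is of class $C^1$.
\end{proof}

\section{Convexity of minimizers}\label{sec:convex}

Extend $u$ analytically across the free boundary. This gives a connected open set $\mathcal O$, with $\overline\omega\cap K\subset\mathcal O\subset K$, and a solution $U$ of $-\Delta U=U$ in $\mathcal O$, such that $U=u$ in $\omega$ and $U<0$ in $\mathcal O\setminus\overline\omega$. Let $\kappa$ be the curvature of the free boundary, positive where $\omega$ is convex. For $f$ locally Lipschitz in $\mathcal O$ and $\psi\in\mathrm{Lip}_c(\mathcal O)$, set
\[
Q(f,\psi)=\int_\omega(\nabla f\cdot\nabla\psi-f\psi)+\int_{\partial\omega}\kappa f\psi .
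\]
On the free boundary we have $\nabla U=-\nu$ and $\Delta U=0$, whence $D^2U\,\nu=\kappa\nu$. So $\partial_\nu(\partial_eU)+\kappa\,\partial_eU=0$ for every $e\in\Sp$, and
\begin{equation}\label{jacobi}
Q(\partial_eU,\psi)=0\qquad\text{for all }\psi\in\mathrm{Lip}_c(\mathcal O).
\end{equation}

The next result is the key step. It is here that we profit from the absence of a box.

\begin{Proposition}\label{prop:nodal}
Let $e\in\Sp$ and let $\mathcal N$ be a connected component of $\{x\in\omega\mid\partial_eu(x)>0\}$. Then $\overline{\mathcal N}$ contains a point $z\in\Sigma$ with $\nu(z)\cdot e<0$.
\end{Proposition}

\begin{proof}
Write $\phi=\partial_eU$ and suppose that the statement fails. By Proposition \ref{prop:C1},
\[
\overline{\mathcal N}\cap\partial K\subset Z:=\{z\in\Sigma\mid\nu(z)\cdot e=0\}.
\]

\emph{Step 1 (Comparison with a translate).} For small $\tau>0$ let $u_\tau=u(\cdot+\tau e)$, and set $\ell=\int(e\cdot\theta)^+d\mu=\int(e\cdot\theta)^-d\mu$. A function supported in $\overline K\cup(\overline K-\tau e)$ satisfies $L_\mu\leq L_\mu(u)+\tau\ell$. A function supported in $\overline K\cap(\overline K-\tau e)$ satisfies $L_\mu\leq L_\mu(u)-\tau\ell$. Consider the two pairs
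\[
(v_\tau,\beta_\tau)=\big(\max\{u,u_\tau\},\,L_\mu(u)+\tau\ell\big)\qquad\text{and}\qquad(v_\tau,\beta_\tau)=\big(\min\{u,u_\tau\},\,L_\mu(u)-\tau\ell\big).
\]
The two corresponding values of $q(v_\tau)+V(v_\tau)+\beta_\tau$ add up to $2g(\mu)$. Hence, for one of the two choices and along a sequence $\tau\to0^+$,
\begin{equation}\label{choice}
q(v_\tau)+V(v_\tau)+\beta_\tau\leq g(\mu).
\end{equation}
We fix this choice and this sequence. In the first case let $G_\tau=\max\{U,U(\cdot+\tau e)\}$ and $f=\max\{\phi,0\}$. In the second case replace both maxima by minima. On compact subsets of $\mathcal O$ we have $v_\tau=G_\tau^+$, and $(G_\tau-U)/\tau\to f$ in the sense required by Lemma \ref{lem:second}.

As $\omega$ is of class $C^1$, we have $V(v_\tau)=V(u)+O(\tau)$. Then \eqref{choice} gives $q(v_\tau)\leq C\tau$, and \eqref{scale} gives $q(v_\tau)\geq-C\tau$. We may thus assume that $q(v_\tau)/\tau\to\sigma\in\R$.

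\emph{Step 2 (A second order inequality).} We claim that
\begin{equation}\label{stab}
2Q(f,\psi)+Q(\psi,\psi)\geq0\qquad\text{for all }\psi\in\mathrm{Lip}_c(\mathcal O)\text{ with }\int_{\partial\omega}\psi=\sigma .
\end{equation}
Let $\tilde v_\tau=(G_\tau+\tau\psi)^+$ on $\supp\psi$, and $\tilde v_\tau=v_\tau$ elsewhere. For small $\tau$ we have $\supp\psi\subset K\cap(K-\tau e)$, so $L_\mu(\tilde v_\tau)\leq\beta_\tau$. By Lemma \ref{lem:second},
\[
q(\tilde v_\tau)=q(v_\tau)-\tau\int_{\partial\omega}\psi+o(\tau)=o(\tau).
\]
Thus $R(\tilde v_\tau)-1=o(\tau)$, while $\|\tilde v_\tau\|_2^2-V(\tilde v_\tau)-\frac12\beta_\tau=O(\tau)$ by \eqref{norm}. Now \eqref{key} and \eqref{choice} give
\[
q(\tilde v_\tau)+V(\tilde v_\tau)\geq q(v_\tau)+V(v_\tau)+o(\tau^2),
\]
and \eqref{stab} follows from Lemma \ref{lem:second}.

\emph{Step 3 (A null direction).} Let $\psi_0=\phi\,\chi_{\overline{\mathcal N}}$, which is locally Lipschitz on $\overline\omega\cap K$. We truncate it near $Z$. By Proposition \ref{prop:C1}, $\phi$ tends to zero at $Z$, and $j:=|\partial_{e^\perp}U|\geq\frac12$ in the part of $\omega$ that lies in a neighborhood of $Z$. Take a smooth $\zeta\geq0$, supported in this neighborhood and equal to $1$ near $Z$. Set
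\[
\psi_\eps=(\phi-\eps\zeta j)^+\chi_{\overline{\mathcal N}}.
\]
Then $\psi_\eps\uparrow\psi_0$ as $\eps\downarrow0$. Each $\psi_\eps$ has compact support in $\overline\omega\cap K$, so it extends to an element of $\mathrm{Lip}_c(\mathcal O)$.

On $\mathcal N$, either $f=\phi$ or $f=0$. By \eqref{jacobi}, $Q(f,\psi_\eps)=0$. Also $Q(j,\zeta\psi_\eps)=0$, because $\partial_{e^\perp}U$ has locally constant sign on $\overline\omega\cap\supp(\zeta\psi_\eps)$. Hence
\[
Q(\psi_\eps,\psi_\eps)=Q(\phi-\eps\zeta j,\psi_\eps)=-\eps\int_{\mathcal N}\nabla\zeta\cdot(j\nabla\psi_\eps-\psi_\eps\nabla j)=O(\eps),
\]
since $\overline{\mathcal N}\cap\supp\nabla\zeta$ is a compact subset of $K$.

Moreover, $\int_{\partial\omega\cap K}\psi_0>0$. Otherwise $\psi_\eps\in H^1_0(\omega)$ and $q(\psi_\eps)\to0$, so $\psi_0$ would be a first eigenfunction of $\omega$. This is impossible, since $\psi_0$ vanishes where $\phi<0$.

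\emph{Step 4 (Contradiction).} The numbers $t_\eps=\sigma/\int_{\partial\omega}\psi_\eps$ converge to some $t_0\in\R$. Given $\varphi\in C_c^\infty(\omega)$ and $s\in\R$, apply \eqref{stab} to $\psi=t_\eps\psi_\eps+s\varphi$ and let $\eps\to0$. By Step 3,
\[
2s\,Q(f+t_0\psi_0,\varphi)+s^2Q(\varphi,\varphi)\geq0 .
\]
As $s$ is arbitrary, $F=f+t_0\psi_0$ solves $-\Delta F=F$ in $\omega$, and so it is analytic.

Let $z_-$ and $z_+$ be points where $x\cdot e$ attains its minimum and its maximum over $\overline\omega$. They are contact points with $\nu(z_\pm)=\pm e$, so they do not belong to $\overline{\mathcal N}$. We have $\phi>0$ near $z_-$ and $\phi<0$ near $z_+$. Hence $F=f$ vanishes identically near one of these points and is nonzero near the other. This contradicts the connectedness of $\omega$.
\end{proof}

\begin{Proposition}\label{prop:convex}
The set $\omega$ is convex.
\end{Proposition}

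\begin{proof}
Let $Y=\overline\omega\cup(\R^2\setminus\overline K)$, and extend $X$ to $Y$ by $X=\nabla\dist(\cdot,K)$ outside $\overline K$. By Lemma \ref{lem:blowup} and Proposition \ref{prop:C1}, $X$ is continuous on $Y$. Also $X(x)-x/|x|\to0$ as $|x|\to\infty$. For $e\in\Sp$ set
\[
Y_e=\{x\in Y\mid X(x)\cdot e>0\}.
\]
The sets $Y_e$ and $Y_{-e}$ are disjoint, and $\rho e\in Y_e$ for all large $\rho$, uniformly in $e$.

Each $Y_e$ is path connected. Indeed, Proposition \ref{prop:nodal}, applied to $-e$, shows that every point of $Y_e\cap\overline\omega$ can be joined in $Y_e$ to a contact point. Contact points and exterior points can be joined, along normal rays, to the convex $C^1$ curve $\{\dist(\cdot,K)=1\}$. This curve meets $Y_e$ in a single arc.

\emph{Step 1 (There are no holes).} The boundary of $\omega$ consists of finitely many disjoint $C^1$ Jordan curves. Suppose that one of them, $\Gamma$, bounds a hole $H$. Let $x_1$ be a maximum point of $u$, and let $x_2\in H$.

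For every $e$, each loop in $Y_e$ has winding number zero about $x_1$ and $x_2$. To see this, note first that the loop misses $x_1$ and $H$, and that the connected unbounded set $Y_{-e}$ lies in the unbounded component of its complement. The point $x_1$ lies in $\overline{Y_{-e}}$, because $u$ is analytic and nonconstant along the chord of $\omega$ through $x_1$ with direction $e$. The set $\overline H$ meets $Y_{-e}$, because $\nu=-e$ at some point of $\Gamma$.

Identify $\R^2$ with $\mathbb C$ and fix a large $\rho$. For $x\in\Gamma\cap Y_e$, let $\vartheta(x,e)$ be the value of $\arg\frac{x-x_1}{x-x_2}$ obtained by continuation along a path in $Y_e$, starting from the principal value at $\rho e$. By the above, it does not depend on the path. A path in $Y_e$ also lies in $Y_{e'}$ for $e'$ close to $e$, so $\vartheta(x,e)$ is locally constant in $e$. For fixed $x$, the admissible directions $e$ form a half-circle. Hence $\vartheta$ does not depend on $e$, and it is a continuous branch of $\arg\frac{x-x_1}{x-x_2}$ on the whole of $\Gamma$. This is impossible, since $\Gamma$ surrounds $x_2$ but not $x_1$.

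\emph{Step 2 (There are no pockets).} Now $\partial\omega$ is a Jordan curve. If $\partial K\subset\partial\omega$, then $\omega=K$ and we are done. Otherwise, since the extreme points of $\overline K$ lie in $\partial\omega$, some component of $\partial K\setminus\partial\omega$ is an open segment with endpoints $z_1,z_2\in\Sigma$. Choose coordinates in which this segment is horizontal, $K$ lies below it, and $z_1$ is its left endpoint.

The segment and an arc $\Gamma\subset\partial\omega$ from $z_1$ to $z_2$ enclose a region $H\subset K\setminus\overline\omega$, which lies to the left of $\Gamma$. Thus $\nu\cdot e_1>0$ where $\Gamma$ descends, and $\nu\cdot e_1<0$ where it ascends. Looking before and after a lowest point of $\Gamma$, we find $y_1\in\Gamma\cap Y_{e_1}$ and $y_2\in\Gamma\cap Y_{-e_1}$, with $y_1$ preceding $y_2$.

Let $S$ be the closed vertical half-strip above the segment. Since $X=e_2$ on $S\cap Y$, the sets $Y_{\pm e_1}$ avoid $H\cup S$. For large $\rho$ we can join, inside $\overline B_\rho$, the point $y_1$ to $\rho e_1$ in $Y_{e_1}$, and the point $y_2$ to $-\rho e_1$ in $Y_{-e_1}$. Both paths lie in the closure of the Jordan domain $B_\rho\setminus(\overline H\cup S)$. On its boundary, their endpoints appear in the cyclic order $-\rho e_1,\ y_1,\ y_2,\ \rho e_1$. So the paths meet, which contradicts $Y_{e_1}\cap Y_{-e_1}=\emptyset$.
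\end{proof}

\section{Uniqueness of minimizers}\label{sec:unique}

By Propositions \ref{prop:convex} and \ref{prop:logconcave}, the matrix $D^2\log u$ is negative definite in $\omega$. In particular, the maximum point is the only critical point of $u$.

\begin{Lemma}\label{lem:P}
The function $P=|\nabla u|^2+u^2$ satisfies $P>1$ at every noncritical point of $\omega$.
\end{Lemma}

\begin{proof}
Using $\Delta u=-u$, at noncritical points we find
\[
\nabla P\cdot\nabla u=-2D^2u\,(\nabla^\perp u,\nabla^\perp u)=-2u\,D^2\log u\,(\nabla^\perp u,\nabla^\perp u)>0.
\]
So $P$ strictly decreases along the flow of $-\nabla u$, whose nonconstant trajectories approach $\partial\omega$. By Proposition \ref{prop:C1}, $\liminf P\geq1$ at $\partial\omega$.
\end{proof}

\begin{Proposition}\label{prop:unique}
For every $\mu\in\mathcal M$, the positivity sets of any two minimizers of \eqref{aux} are translates of each other.
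\end{Proposition}

\begin{proof}
Let $u_0,u_1$ be minimizers, normalized by \eqref{norm}, with positivity sets $\omega_0,\omega_1$. For $p\in\R^2$ and $0\leq t\leq1$ define
\[
w_i(p)=\max_{x\in\omega_i}\big(\log u_i(x)+p\cdot x\big),\qquad w_t=(1-t)w_0+tw_1,\qquad M_t=D^2w_t,\qquad T=1+|p|^2.
\]
For $i=0,1$, the map $\nabla w_i:\R^2\to\omega_i$ is the inverse of $-\nabla\log u_i$. Hence $M_t$ is positive definite, and $\nabla w_t$ is a diffeomorphism of $\R^2$ onto an open set $\omega_t\subset(1-t)\omega_0+t\omega_1$. Define $u_t=0$ outside $\omega_t$, and
\[
u_t(\nabla w_t(p))=e^{w_t(p)-p\cdot\nabla w_t(p)}=u_0(\nabla w_0(p))^{1-t}\,u_1(\nabla w_1(p))^t .
\]
At the point $\nabla w_t(p)$ we have $\nabla\log u_t=-p$ and $D^2\log u_t=-M_t^{-1}$. Therefore, as functions of $p$,
\begin{equation}\label{legendre}
\Delta u_t+u_t=u_t\Big(T-\frac{\tr M_t}{\det M_t}\Big),\qquad P_t:=|\nabla u_t|^2+u_t^2=Tu_t^2=P_0^{1-t}P_1^t .
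\end{equation}
The functions $P_t$ are uniformly bounded. So $u_t\to0$ as $|p|\to\infty$, and $u_t$ is a Lipschitz element of $\mathcal H$.

By \eqref{legendre}, $\tr M_i=T\det M_i$ for $i=0,1$. It follows that the matrices $M_i-T^{-1}I$ are positive definite, and that both have determinant $T^{-2}$. The eigenvalues of $(M_0-T^{-1}I)^{-1}(M_1-T^{-1}I)$ are thus $s$ and $1/s$, for some $s>0$, and
\[
\mathcal D:=-\det(M_1-M_0)=\frac{(s-1)^2}{sT^2}\geq0,
\]
with equality only where $M_0=M_1$. The determinant of a $2\times2$ matrix is a quadratic form and the trace is linear, so
\[
\det M_t=(1-t)\det M_0+t\det M_1+t(1-t)\mathcal D,\qquad T\det M_t-\tr M_t=t(1-t)\,T\mathcal D .
\]
Integrating the first identity, we see that $\mathcal D$ is integrable and
\begin{equation}\label{areagain}
V(u_t)=(1-t)V(u_0)+tV(u_1)+t(1-t)\int_{\R^2}\mathcal D\,dp .
\end{equation}
The second identity shows that $\Delta u_t+u_t\geq0$ in $\omega_t$. Multiply this function by $(u_t-\eps)^+$, integrate by parts, let $\eps\to0$ and change variables. We obtain
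\begin{equation}\label{energygain}
q(u_t)=-\int_{\omega_t}u_t(\Delta u_t+u_t)\,dx=-t(1-t)\int_{\R^2}P_t\,\mathcal D\,dp .
\end{equation}

We apply \eqref{key} with $v=u_t$ and $\beta=(1-t)L_\mu(u_0)+tL_\mu(u_1)$. As $t\to0^+$, we have $\|u_t\|_2\to\|u_0\|_2$ by dominated convergence, and $R(u_t)-1=O(t)$ by \eqref{energygain}. By \eqref{norm}, the last term of \eqref{key} is then $o(t)$. Since both $u_0$ and $u_1$ achieve $g(\mu)$, formulas \eqref{areagain} and \eqref{energygain} give
\[
t(1-t)\int_{\R^2}(P_t-1)\,\mathcal D\,dp\leq o(t).
\]
Hence $\int(P_0-1)\mathcal D\,dp\leq0$, and Lemma \ref{lem:P} forces $\mathcal D\equiv0$. So $M_0\equiv M_1$, the map $\nabla w_1-\nabla w_0$ is constant, and $\omega_1$ is a translate of $\omega_0$.
\end{proof}

\section{Conclusion of the proof of the main results}\label{Sec_proof}\label{sec:end}

For a bounded convex open set $\Omega$ with $\lambda_1(\Omega)<1$, let
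\begin{equation}\label{Adef}
A(\Omega):=\min\{V(v)\mid v\in\mathcal H\cap H^1_0(\Omega),\ R(v)\leq1\}.
\end{equation}
The minimum exists by the argument of Lemma \ref{lem:exist}. Although this problem is not convex, it has no duality gap.

\begin{Proposition}\label{prop:dual}
We have
\begin{equation}\label{duality}
A(\Omega)=\max_{\mu\in\mathcal M}\Big(g(\mu)-\int_{\Sp}h_\Omega\,d\mu\Big).
\end{equation}
If $\mu$ achieves the maximum, then every minimizer of \eqref{Adef} is a minimizer of \eqref{aux}.
\end{Proposition}

\begin{proof}
Denote the quantity to be maximized by $\Phi(\mu)$. Clearly $\Phi\leq A(\Omega)$. As an infimum of continuous affine functions, $\Phi$ is weakly-$*$ upper semicontinuous. Since $\lambda_1(\Omega)<1$, some admissible $v_0$ has compact support in $\Omega$. This gives
\begin{equation}\label{coercive}
\Phi(\mu)\leq V(v_0)-\delta\,\mu(\Sp)\qquad\text{for some }\delta>0.
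\end{equation}
Hence, for $\eps>0$, the function $\Phi$ has a maximizer $\mu_\eps$ on $\mathcal M_\eps=\{\mu\in\mathcal M\mid\mu\geq\eps\,d\theta\}$. Let $C$ be the positivity set of a minimizer for $g(\mu_\eps)$. It exists by Lemma \ref{lem:exist}, and it is convex by Proposition \ref{prop:convex}. We claim that
\begin{equation}\label{variational}
\int(h_C-h_\Omega)\,d(\mu'-\mu_\eps)\leq0\qquad\text{for all }\mu'\in\mathcal M_\eps .
\end{equation}

Let $\mu^t=(1-t)\mu_\eps+t\mu'$, and let $C_t$ be the convex positivity set of a minimizer for $g(\mu^t)$. Then
\[
\Phi(\mu_\eps)\geq\Phi(\mu^t)=|C_t|+\int(h_{C_t}-h_\Omega)\,d\mu^t\geq\Phi(\mu_\eps)+t\int(h_{C_t}-h_\Omega)\,d(\mu'-\mu_\eps).
\]
The sets $C_t$ have bounded perimeter and $\lambda_1(C_t)=1$. After translations, and along a sequence $t\to0^+$, they converge to a bounded convex open set $C_0$ with $\lambda_1(C_0)=1$. Letting $t\to0$ in $|C_t|+\int h_{C_t}d\mu^t\leq|C|+\int h_C\,d\mu^t$, we see that $C_0$ is optimal for $\mu_\eps$. By Proposition \ref{prop:unique}, $C_0$ is a translate of $C$. This proves \eqref{variational}.

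Next we show that a translate of $C$ lies in $\Omega$; this is the containment criterion of Lutwak \cite{Lu}. Translate $C$ so that $d:=\max_{\Sp}(h_C-h_\Omega)$ is as small as possible. The origin then belongs to the convex hull of the set of maximum points, since otherwise a small translation would decrease $d$. So this set carries a probability measure $\eta\in\mathcal M$. Taking $\mu'=\mu_\eps+\eta$ in \eqref{variational} gives $d\leq0$. Thus $C\subset\Omega$ and $|C|\geq A(\Omega)$.

Taking $\mu'=\eps\,d\theta$ in \eqref{variational}, we now get
\[
\Phi(\mu_\eps)=|C|+\int(h_C-h_\Omega)\,d\mu_\eps\geq A(\Omega)+\eps\int(h_C-h_\Omega)\,d\theta\geq A(\Omega)-\eps\operatorname{Per}(\Omega).
\]
By \eqref{coercive}, the measures $\mu_\eps$ have a weak-$*$ limit point $\mu\in\mathcal M$ as $\eps\to0$, and $\Phi(\mu)\geq A(\Omega)$. This proves \eqref{duality}. Finally, if $u$ minimizes \eqref{Adef} and $\mu$ maximizes $\Phi$, then
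\[
V(u)+L_\mu(u)\leq A(\Omega)+\int h_\Omega\,d\mu=g(\mu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a dilation we may assume that $c_a(\Omega)=1$. By Proposition \ref{prop:known}, every $v\in\mathcal H\cap H^1_0(\Omega)$ with $R(v)\leq1$ and $V(v)\leq a$ satisfies $V(v)=a$, and such functions exist. So $A(\Omega)=a$. Also $\lambda_1(\Omega)<1$, since the first eigenfunction of $\Omega$ is positive everywhere.

Fix a maximizer $\mu$ in \eqref{duality}. Let $\omega^*$ be any solution of \eqref{onephase}, with first eigenfunction $u\geq0$. Then $u$ minimizes \eqref{Adef}, hence also \eqref{aux}. By Propositions \ref{prop:C1} and \ref{prop:convex}, the positivity set $\omega$ of its continuous representative is convex and of class $C^1$. By Proposition \ref{prop:unique}, it is determined up to translations.

It remains to identify $\omega^*$ with $\omega$. Since $u$ vanishes quasi-everywhere outside $\omega^*$, the set $\omega\setminus\omega^*$ has zero capacity. As $|\omega|=|\omega^*|=a$, we get $|\omega^*\setminus\omega|=0$. Since $\omega^*$ is open and $\omega$ is open and convex, $\omega^*\subset\omega$.
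\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
The minimizers of \eqref{Adef} have open positivity sets, so $A_\lambda(\Omega)=\lambda^{-1}A(\sqrt\lambda\,\Omega)$. By \eqref{duality}, $A(\Omega)$ is a supremum of affine functions of $h_\Omega$. Support functions are linear under Minkowski combinations, and $\lambda_1((1-t)\Omega_0+t\Omega_1)<\lambda$ by Proposition \ref{prop:logconcave}. This proves i).

In particular, $s\mapsto A(s\Omega)$ is positive, nonincreasing and convex, and so is $\lambda\mapsto A(\sqrt\lambda\,\Omega)$. Multiplying by $1/\lambda$, we find that $\lambda\mapsto A_\lambda(\Omega)$ is strictly decreasing and strictly convex. The previous proof shows that $A_{c_a(\Omega)}(\Omega)=a$. Hence $a\mapsto c_a(\Omega)$ is strictly decreasing and strictly convex as well. Testing with homothetic copies of $\Omega$, we see that it tends to $\lambda_1(\Omega)$ as $a\to|\Omega|$. Given $a$, let $-m<0$ be the slope of a supporting line at $a$. Then $a'\mapsto c_{a'}(\Omega)+ma'$ attains its minimum over $(0,|\Omega|]$ only at $a'=a$, which proves ii).
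\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partitions}]
Suppose that the convex hull $D\subset\Omega$ of $\omega_i$ meets no other cell. Then $\omega_i$ minimizes $\lambda_1$ among the open subsets of $D$ with the same area. If $|\omega_i|<|D|$, Theorem \ref{thm:main} in the box $D$ shows that $\omega_i$ is convex, which contradicts $|\omega_i|<|D|$. So $|\omega_i|=|D|$ and $\lambda_1(\omega_i)=\lambda_1(D)$. Hence $D\setminus\omega_i$ has zero capacity, which proves i).

By Theorem \ref{thm:BM},
\[
\sum_{i=1}^k\lambda_1(\omega_i)\geq\sum_{i=1}^kc_{|\omega_i|}(\Omega)\geq k\,c_{a/k}(\Omega).
\]
Equality holds exactly when every $\omega_i$ has area $a/k$ and achieves $c_{a/k}(\Omega)$. By Theorem \ref{thm:main}, the cells are then translates of one convex set. Conversely, $k$ disjoint translates of that set inside $\Omega$ form an admissible partition which attains the bound.
\end{proof}

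\appendix

\section{Auxiliary results}\label{app}

\subsection{Deformations}

We use the notation of Section \ref{sec:convex}. The following is the usual second variation formula, in a version that allows Lipschitz perturbations.

\begin{Lemma}\label{lem:second}
Let $\psi\in\mathrm{Lip}_c(\mathcal O)$, and let $\mathcal O'\Subset\mathcal O$ be a neighborhood of $\supp\psi$. Let $G_\tau=U+\tau f_\tau$ in $\mathcal O'$, where the $f_\tau$ are uniformly Lipschitz, $f_\tau\to f$ uniformly and $\nabla f_\tau\to\nabla f$ almost everywhere as $\tau\to0^+$. Suppose that $v_\tau,\tilde v_\tau\in\mathcal H$ coincide outside $\supp\psi$, and that $v_\tau=G_\tau^+$ and $\tilde v_\tau=(G_\tau+\tau\psi)^+$ in $\mathcal O'$. Then
\begin{align*}
V(\tilde v_\tau)-V(v_\tau)&=\tau\int_{\partial\omega}\psi+o(\tau),\\
(q+V)(\tilde v_\tau)-(q+V)(v_\tau)&=\tau^2\big(2Q(f,\psi)+Q(\psi,\psi)\big)+o(\tau^2).
\end{align*}
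\end{Lemma}

\begin{proof}
Let $s$ be the signed distance to the free boundary, positive outside $\omega$. Then $U=-s+\frac12\kappa s^2+O(s^3)$. In normal coordinates, the positivity sets of $v_\tau$ and $\tilde v_\tau$ are
\[
\{s<\tau f+o(\tau)\}\qquad\text{and}\qquad\{s<\tau(f+\psi)+o(\tau)\},
\]
with $f$ and $\psi$ evaluated on $\partial\omega$. This gives the first formula.

Let $b=1-|\nabla U|^2+U^2=2\kappa s+O(s^2)$. For any Lipschitz function $G$,
\[
|\nabla G|^2-G^2+1=\big(|\nabla(G-U)|^2-(G-U)^2\big)+2\big(\nabla U\cdot\nabla G-UG\big)+b .
\]
Integrate over $\{G>0\}\cap\mathcal O'$, first for $G=G_\tau+\tau\psi$ and then for $G=G_\tau$, and subtract. The middle terms cancel, because $-\Delta U=U$ and $\tilde v_\tau-v_\tau$ has compact support in $\mathcal O'$. Up to $o(\tau^2)$, the first terms contribute
\[
\tau^2\int_\omega\big(2\nabla f\cdot\nabla\psi+|\nabla\psi|^2-2f\psi-\psi^2\big),
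\]
and the last terms contribute $\tau^2\int_{\partial\omega}\kappa\big((f+\psi)^2-f^2\big)$.
\end{proof}

\subsection{Quoted results}

\begin{Proposition}[\cite{BHP,BL}]\label{prop:known}
Let $D\subset\R^2$ be a bounded connected open set and let $0<a<|D|$. The minimum of $R$ among the nonzero $v\in H^1_0(D)$ with $|\{v\neq0\}|\leq a$ is achieved and equals $c=c_a(D)$. Every minimizer $u\geq0$ is bounded and locally Lipschitz in $D$. It satisfies $|\{u>0\}|=a$ and $-\Delta u\leq cu$ in $D$, with equality in $\{u>0\}$. The set $\partial\{u>0\}\cap D$ is locally an analytic curve with $\{u>0\}$ on one side, and $u$ is analytic up to it.
\end{Proposition}

The next statement combines De Silva's theorem with the Schauder estimates.

\begin{Proposition}[\cite{DS}]\label{prop:DS}
There are universal constants $\bar\eps,\gamma>0$ with the following property. Let $v\geq0$ be a viscosity solution in $B_1$ of
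\[
\Delta v=F\ \text{ in }\{v>0\},\qquad|\nabla v|=1\ \text{ on }\partial\{v>0\},
\]
where $F$ is continuous and $0\in\partial\{v>0\}$. If $|F|\leq\bar\eps$ and $(x_2-\bar\eps)^+\leq v\leq(x_2+\bar\eps)^+$, then in $B_{1/4}$ the free boundary is a $C^{1,\gamma}$ graph and $v$ is $C^{1,\gamma}$ up to it, with universal bounds.
\end{Proposition}

\begin{Proposition}[\cite{BrLi,CF,KL}]\label{prop:logconcave}
If $u$ is the positive first Dirichlet eigenfunction of a bounded convex open set, then $D^2\log u$ is negative definite in that set. If $\Omega_0,\Omega_1$ are bounded convex open sets and $0<t<1$, then $\lambda_1((1-t)\Omega_0+t\Omega_1)\leq(1-t)\lambda_1(\Omega_0)+t\lambda_1(\Omega_1)$.
\end{Proposition}

\end{document}
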